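\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\B}{B}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Xbar}{\overline{\cX}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
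\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}

\title{Griffiths groups of Hilbert modular threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Griffiths group of a threefold measures the difference between homological and algebraic equivalence for curves on it. The conjectures of Beilinson and Bloch suggest that it often has infinite rank over $\Qbar$, where arguments based on a very general member of a family are unavailable. We prove this for Hilbert modular threefolds. For every totally real cubic field and all but finitely many primes $p$, the threefold of level $\Gamma_0(p)$ has a Griffiths group of infinite rank, and the same follows for almost all levels $N$. The cycles are differences of conjugate modular curves. We separate them by an invariant of algebraic equivalence which counts their supersingular points modulo $2$.
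\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
Let $V$ be a smooth projective threefold over an algebraically closed field of characteristic $0$, and let $\B_1(V)$ be its group of $1$-cycles modulo algebraic equivalence. The \textit{Griffiths group} $\Gr_1(V)\subset \B_1(V)$ consists of the homologically trivial classes. Griffiths \cite{Griffiths} found that it can contain elements of infinite order, and Clemens \cite{Clemens} showed that it has infinite rank for a very general quintic. Nori \cite{Nori} and Voisin \cite{Voisin} obtained the same conclusion for very general abelian threefolds and very general non-rigid Calabi--Yau threefolds.

These theorems say nothing about a given threefold over a number field. There the rank should be governed by the order of vanishing of an $L$-function \cite{Bloch}, and quadratic twists with root number $-1$ lead one to expect infinite rank over $\Qbar$ in many cases. This has been proved for certain varieties built from elliptic curves, such as Kuga--Sato varieties \cite{Schoen} and many cubes $E^3$ \cite{SS1}.

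\subsection{Main Results}
We settle the question for Hilbert modular threefolds of almost all levels. Let $F$ be a totally real cubic field with ring of integers $\cO$. Let $\Gamma_0(N)$ be the group of matrices in $\mathrm{GL}_2(\cO)$ with totally positive determinant and lower left entry in $N\cO$, and put $M_0(N)=\Gamma_0(N)\backslash\mathbb{H}^3$. By the Griffiths group of such a quotient we mean that of a smooth projective model. Whether its rank is finite does not depend on the model (Proposition \ref{birational}).

Our cycles come from the map $E\mapsto E\otimes_\Z\cO$. Call a prime $q$ \textit{admissible} if it splits completely in the narrow ray class field of $F$ of modulus $4$. Then $(E\otimes\cO)[q]\cong E[q]^3$, so three distinct subgroups $L_1,L_2,L_3\subset E$ of order $q$ define a quotient of $E\otimes\cO$. As the data vary, these quotients trace out two irreducible curves $C_q^+$ and $C_q^-$ on $M_0(p)$, for any prime $p\neq q$. They are exchanged by $\sqrt q\mapsto-\sqrt q$; see \S\ref{special}.

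\begin{theorem}\label{THM1}
For every totally real cubic field $F$ there is a constant $p_0$ such that, for every prime $p>p_0$, the Griffiths group of $M_0(p)$ has infinite rank. More precisely, the cycles $C_q^+-C_q^-$ are linearly independent modulo algebraic equivalence as $q$ runs over a set of admissible primes of positive density.
\end{theorem}

There is no condition on the splitting of $p$ in $F$, and no hypothesis on $L$-values.

The proof uses the bad reduction at $p$. Near a superspecial point the integral model is a product of three nodal curves. We use this to construct a homomorphism $I$ from $\B_1$ to a quotient of the group of $\Q/\Z$-valued functions on the superspecial points (Theorem \ref{invariant}). A modular curve contributes $\frac12$ each time it passes through such a point.

Two difficulties remain. First, $I$ takes torsion values, so it only shows that a cycle is non-zero. We therefore apply a Hecke operator $t$, independent of $p$, which kills the $2$-power torsion classes defined over quadratic fields. Second, we need infinitely many $q$ for a single $p$. We begin in the opposite order, with one prime $q_0$ fixed and $p$ large. The curves in $t(C_{q_0}^+-C_{q_0}^-)$ then have too many supersingular points for their contributions to cancel. Once $p$ is fixed, the invariant depends on $q$ only through a Frobenius class, and Chebotarev's theorem supplies the other primes.

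Passing to covers gives a statement for general level.

\begin{theorem}\label{THM2}
If $N$ has a prime factor greater than $p_0$, then the Griffiths group of $\Gamma\backslash\mathbb{H}^3$ has infinite rank for every subgroup $\Gamma\subset\Gamma_0(N)$ of finite index. In particular:
\begin{enumerate}
\item the number of $N\le x$ for which the Griffiths group of $M_0(N)$ has finite rank is $O((\log x)^c)$, where $c$ depends only on $F$;
\item every Hilbert modular threefold has a finite cover whose Griffiths group has infinite rank.
\end{enumerate}
\end{theorem}

We have not computed $p_0$. The method needs a prime in the level, and gives no information about $M_0(1)$.

\subsection{Future Directions}
\subsubsection{Other threefolds}
Theorem \ref{invariant} is not specific to Hilbert modular varieties. Quaternionic Shimura threefolds have the same local models at Iwahori level, and we expect the argument to extend to those which contain a Shimura curve.

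\subsubsection{Selmer groups}
The middle cohomology of $M_0(p)$ contains the $8$-dimensional Asai representations of Hilbert newforms. A comparison of $I$ with the $2$-adic Abel--Jacobi map should give non-zero Selmer classes for many quadratic twists of one of them. We do not prove such a comparison.

\subsection{Related Works}
Modular curves on Hilbert modular threefolds and their quaternionic forms were studied by Liu \cite{YLiu} and Liu--Tian \cite{LT}, with the aim of bounding Selmer groups. Their results assume the non-vanishing of a central $L$-value or of an Abel--Jacobi class. We know of no earlier proof of infinite rank for a Hilbert modular threefold.

The work closest to ours in method is that of Shnidman and Sweeting \cite{SS1,SS2} on triple products of curves. They extract a torsion invariant of the modified diagonal from semistable reduction, and deduce infinite order from bounds on global torsion. Their invariant is computed with the weight spectral sequence. Ours is defined directly on all $1$-cycles. Its invariance under algebraic equivalence rests on the vanishing of a determinant, an idea due to Zharkov \cite{Zharkov} for tropical Jacobians; see also \cite{Ritter}.

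Bounding torsion cycles by \'etale cohomology goes back to Bloch and Merkurjev--Suslin \cite{MS,CTSS}, and is used for Heegner cycles in \cite{Schoen,BDLP}. Proving independence by placing cycles in distinct eigenspaces is the device of Schoen \cite{Schoen} and Nori \cite{Nori}. A comparison between a bounded number of exceptional points and the number of supersingular points, as in Proposition \ref{nonzero}, is used for divisors on $X_0(p)$ by Lupoian and Rawson \cite{LR}.

\subsection{Notation and Conventions}
\begin{itemize}
\item $d_F$, $\mathfrak d$ : the discriminant and the different of $F$;
\item $\cO^\times_+$ : the group of totally positive units;
\item $p$ : a prime not dividing $2d_F$;
\item $k$, $R$, $K$ : the field $\overline{\F}_p$, its ring of Witt vectors, and $R[1/p]$;
\item $\val$ : a valuation normalised by $\val(p)=1$;
\item $\B_1(V)$ : $1$-cycles modulo algebraic equivalence, with \textit{integer} coefficients, on a quasi-projective variety $V$ over an algebraically closed field.
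\end{itemize}
We fix embeddings of $\Qbar$ in $\mathbb{C}$ and in $\Kbar$. The group $\B_1$ is unchanged by extension from $\Qbar$ to $\mathbb{C}$.

\subsection{Outline}
Section \ref{cycles} constructs the invariant $I$. Section \ref{geometry} describes the reduction of Hilbert modular threefolds and the group in which $I$ takes values. Section \ref{hecke} introduces the operator $t$ and the modular curves. Sections \ref{proof1} and \ref{proof2} contain the proofs of the two theorems.

\section{One-Cycles and Products of Three Nodes}\label{cycles}
\subsection{Algebraic Equivalence}
We first record some standard properties of $\B_1$.

\begin{proposition}\label{birational}
Let $V$ be an irreducible quasi-projective threefold in characteristic $0$.
\begin{enumerate}
\item The group $\B_1(V)$ has infinite rank if and only if $\Gr_1(\widetilde V)$ does, where $\widetilde V$ is any smooth projective model.
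\item A finite surjection $V'\to V$ induces a surjection $\B_1(V')\otimes\Q\to\B_1(V)\otimes\Q$. If $V=V'/G$ for a finite group $G$, this map is injective on $G$-invariants.
\end{enumerate}
\end{proposition}
\begin{proof}
For a dense open $U\subset V$, the sequence $\B_1(V\setminus U)\to\B_1(V)\to\B_1(U)\to0$ is exact. Its first term has finite rank, by the theorem of N\'eron--Severi applied to resolutions of the components of $V\setminus U$. As $\B_1(\widetilde V)/\Gr_1(\widetilde V)$ also has finite rank, (1) follows.

In (2), every curve on $V$ is the image of a curve on $V'$. The same holds for families of curves, so push-forward is also surjective on algebraically trivial cycles with rational coefficients. The last assertion therefore follows from the corresponding one for Chow groups \cite[Example 1.7.6]{Fulton}.
\end{proof}

\subsection{The Invariant}\label{setting}
In the rest of this section $\cX$ is a flat quasi-projective $R$-scheme whose generic fibre $X$ is a threefold. We suppose given effective Cartier divisors $P_i,Q_i$, for $i=1,2,3$, with $P_i+Q_i=\Div(p)$. Let $\Sigma$ be the intersection of all six. We assume that at every closed point $s\in\Sigma$,
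\begin{equation}\label{localmodel}
\widehat{\cO}_{\cX,s}\cong R[[a_1,b_1,a_2,b_2,a_3,b_3]]/(a_1b_1-p,\ a_2b_2-p,\ a_3b_3-p),
\end{equation}
where $a_i$ and $b_i$ are local equations of $P_i$ and $Q_i$. In particular $\Sigma$ is finite.

\begin{definition}
An \textit{axis} is an irreducible component, meeting $\Sigma$, of the intersection of five of the six divisors. We let $\Lambda\subset(\Q/\Z)^\Sigma$ be the subgroup generated by the functions which are constant on $D\cap\Sigma$ and zero elsewhere, for some axis $D$.
\end{definition}

By \eqref{localmodel}, an axis is a curve which is smooth at its points in $\Sigma$. The equation of the sixth divisor is a local parameter there.

\begin{theorem}\label{invariant}
There is a homomorphism
\[
I:\B_1(X_{\Kbar})\longrightarrow(\Q/\Z)^\Sigma/\Lambda
\]
with the following property. Let $\cC$ be a semistable curve over $R$ with smooth generic fibre, not necessarily proper, and let $f:\cC\to\cX$ be finite. Suppose that each point of $f^{-1}(\Sigma)$ has completed local ring $R[[u,w]]/(uw-p)$, with $f^*P_i=\Div(u)$ for all $i$. Then $I(f_*[\cC_{\Kbar}])$ is the class of the function $s\mapsto\frac12\#f^{-1}(s)$.
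\end{theorem}

The construction uses an angular coordinate on the square $[-\frac12,\frac12]^2$. For a rational point $z$ of its boundary, let $\theta(z)\in\Q/\Z$ be the area of the part of the square swept out by a ray from the origin which turns anticlockwise from $(\frac12,0)$ to $z$. For interior points put $\theta(z)=0$. For rational points $x,y$ of the cube $[-\frac12,\frac12]^3$, define elements of $(\Q/\Z)^3$ by
\[
\Theta(x)=\bigl(\theta(x_2,x_3),\ \theta(x_3,x_1),\ \theta(x_1,x_2)\bigr),\qquad
\varepsilon(x,y)=\Theta(y)-\Theta(x)-\tfrac12\,x\times y .
\]
Along one side of the square, the change in $\theta$ is the signed area of a triangle with a vertex at the origin. Hence
\begin{equation}\label{face}
x_j=y_j=\pm\tfrac12\quad\Longrightarrow\quad\varepsilon_i(x,y)=0\ \text{ for both } i\ne j.
\end{equation}

Fix a projective $R$-scheme $\Xbar$ containing $\cX$ as a dense open subscheme. Let $W$ be a discrete valuation ring dominating $R$, let $\cC$ be a proper semistable curve over $W$, and let $f:\cC\to\Xbar$ be an $R$-morphism. The next definition is unaffected by extending $W$, so we may take $W$ complete with algebraically closed residue field.

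Let $e$ be a node of the special fibre with $f(e)\in\Sigma$, and write its completed local ring as $W[[u,w]]/(uw-c)$. Suppose $c\neq0$. Since $f^*a_i$ divides $p$, it is a unit times $\gamma_iu^{m_i}$, with $\gamma_i\in W$ and $m_i\in\Z$. The points
\[
x=(\val\gamma_i-\tfrac12)_i,\qquad y=x+\val(c)\,m,\qquad\text{where } m=(m_1,m_2,m_3),
\]
record the valuations of the $f^*a_i$ on the two branches at $e$, and they lie in the cube. We put
\[
I(e)=m\cdot\bigl(\Theta(y)-\Theta(x)\bigr)=m\cdot\varepsilon(x,y)\in\Q/\Z .
\]
The two expressions agree because $\det(m,x,y)=0$. Exchanging $u$ and $w$ exchanges $x$ and $y$ and negates $m$, so $I(e)$ is well defined. If $c=0$ we put $I(e)=0$. Finally, define $I(\cC)\in(\Q/\Z)^\Sigma$ by
\[
I(\cC)(s)=\sum_{f(e)=s}I(e).
\]

\begin{proposition}\label{degree}
Let $C$ be a smooth connected projective curve over $\Kbar$ with a morphism to $\Xbar_{\Kbar}$. Then $I(\cC)$ is the same for all semistable models $\cC$ of $C$ which map to $\Xbar$. Denoting it by $I(C)$, we have $I(C')=nI(C)$ for every finite morphism $C'\to C$ of degree $n$, and $I(C)=0$ if $C$ is mapped to a point.
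\end{proposition}
\begin{proof}
The points reducing to $e$ form an open annulus, and $m_i$ is the slope of $\val f^*a_i$ along it. For the first claim we may assume that one model dominates the other. The annulus of $e$ is then subdivided by a chain of nodes with the same slope $m$, whose contributions telescope to $I(e)$. Every other new node above $\Sigma$ has its annulus inside an open disc on which the $f^*a_i$ are invertible. Their valuations are constant on this disc, so the node has slope $0$.

For the second claim we may assume that $C'\to C$ extends to a finite morphism of semistable models \cite{QLiu}. A node above a smooth point has slope $0$. A node $e'$ above $e$, of local degree $n_{e'}$, has the same points $x,y$ as $e$ and has slope $n_{e'}m$. The claim follows as $\sum n_{e'}=n$. For a constant map all slopes are $0$.
\end{proof}

Applying $I$ to normalisations of irreducible curves gives a homomorphism on the $1$-cycles of $\Xbar_{\Kbar}$. It vanishes on curves in the boundary, so it is defined on the $1$-cycles of $X_{\Kbar}$. By Proposition \ref{degree}, $I(\cC)=I(f_*[\cC_{\Kbar}])$ for every proper semistable curve over a finite extension of $R$. This holds also when the generic fibre is singular, since nodes with $c=0$ disappear on normalising.

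The formula of Theorem \ref{invariant} can now be checked. As $f$ is finite, $\cC$ is the preimage of $\cX$ in a projective model mapping to $\Xbar$. The first part of the proof above is local on the dominated model, so we may compute with the nodes of $\cC$. Each node above $\Sigma$ has $m=(1,1,1)$ and $y=-x=(\frac12,\frac12,\frac12)$. It contributes $3\cdot\frac12=\frac12$ in $\Q/\Z$.

\subsection{Variation in Families}
It remains to show that $I$, taken modulo $\Lambda$, is constant in families. We begin over a local base.

\begin{proposition}\label{family}
Let $S$ be a complete regular local ring, flat over $R$, with residue field $k$. Let $\cC$ be a proper semistable curve over $S$ with smooth generic fibre, and let $f:\cC\to\Xbar$ be an $R$-morphism. For $\nu=0,1$, let $\varphi_\nu:S\to W_\nu$ be an $R$-algebra homomorphism, not necessarily local, to a discrete valuation ring dominating $R$. Then
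\[
I(\varphi_0^*\cC)\equiv I(\varphi_1^*\cC)\pmod\Lambda .
\]
\end{proposition}
\begin{proof}
Let $v$ run over the irreducible components of the closed fibre whose generic point maps into $\cX$. At a smooth closed point of the closed fibre, the completed local ring of $\cC$ is $S[[u]]$. This ring is factorial and the primes of $S$ remain prime in it, so every divisor of $p$ is a unit times an element of $S$. Hence there are divisors $\gamma_{v,i}\in S$ of $p$ such that $f^*P_i=\Div(\gamma_{v,i})$ near every such point of $v$ which maps into $\cX$. Put
\[
x_v^\nu=\bigl(\val\varphi_\nu(\gamma_{v,i})-\tfrac12\bigr)_i .
\]

Fix $s\in\Sigma$, and let $E_s$ be the set of nodes of the closed fibre which map to $s$. At $e\in E_s$ the curve is \'etale locally given by $uw=c$, with $0\ne c\in S$. Let $v$ be the component carrying the branch with parameter $u$, and let $v'$ carry the other branch. By \cite[Theorem 4.1]{Holmes}, an element of $S[[u,w]]/(uw-c)$ which becomes invertible over the fraction field of $S$ is the product of a unit, an element of $S$, and a power of $u$ or of $w$. So there is $m_e\in\Z^3$ such that, up to units,
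\[
f^*a_i=\gamma_{v,i}u^{m_{e,i}},\qquad\gamma_{v',i}=\gamma_{v,i}c^{m_{e,i}} .
\]
If $\varphi_\nu(c)=0$ then $m_e=0$, because the $\gamma$'s divide $p$. In all cases, $x_{v'}^\nu-x_v^\nu$ is a rational multiple of $m_e$.

We claim that
\begin{equation}\label{graph}
I(\varphi_\nu^*\cC)(s)=\sum_{e\in E_s}m_e\cdot\bigl(\Theta(x_{v'}^\nu)-\Theta(x_v^\nu)\bigr).
\end{equation}
The nodes of the special fibre of $\varphi_\nu^*\cC$ correspond to the nodes $e$ for which $\varphi_\nu(c)$ is not a unit. Those mapping to $s$ come from $E_s$, and contribute the terms displayed. We must see that the other terms vanish. If $\varphi_\nu(c)$ is a unit then $x_v^\nu=x_{v'}^\nu$, and if $\varphi_\nu(c)=0$ then $m_e=0$. Otherwise the node maps to a proper generisation of $s$, at which some $a_j$ or $b_j$ is a unit. Then $m_{e,j}=0$, and both points lie on the same face $x_j=\pm\frac12$. The term equals $m_e\cdot\varepsilon(x_v^\nu,x_{v'}^\nu)$, which is zero by \eqref{face}. This proves \eqref{graph}.

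Let $n_v(s)\in\Z^3$ be the sum of the slopes leaving $v$: each $e\in E_s$ contributes $m_e$ to $n_v(s)$ and $-m_e$ to $n_{v'}(s)$. The function $f^*a_i/\gamma_{v,i}$ is a unit at smooth points above $s$. So $n_{v,i}(s)$ is the sum of the orders of this function at all points of the normalisation of $v$ which map to $s$. Since $x_{v'}^\nu-x_v^\nu$ is a multiple of $m_e$,
\[
\sum_v n_v(s)\cdot(x_v^0\times x_v^1)=\sum_{e\in E_s}\bigl(\det(m_e,x_v^0,x_v^1)-\det(m_e,x_{v'}^0,x_{v'}^1)\bigr)=0 .
\]
Together with \eqref{graph}, this gives
\begin{equation}\label{difference}
I(\varphi_0^*\cC)(s)-I(\varphi_1^*\cC)(s)=\sum_v n_v(s)\cdot\varepsilon(x_v^0,x_v^1).
\end{equation}

We show that each summand, as a function of $s$, lies in $\Lambda$. We may assume that $f(v)$ meets $\Sigma$. Let $J$ be the set of $j$ such that the generic point of $v$ does not map into $P_j\cap Q_j$. For $j\in J$, the element $\gamma_{v,j}$ is $1$ or $p$ up to a unit, so $x_v^0$ and $x_v^1$ lie on the same face $x_j=\pm\frac12$.
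\begin{itemize}
\item If $J$ is empty, then $v$ is contracted to a point of $\Sigma$. All $n_v(s)$ vanish, since a rational function on a proper curve has a divisor of degree $0$.
\item If $\#J\ge2$, then $\varepsilon(x_v^0,x_v^1)=0$ by \eqref{face}.
\item If $J=\{i\}$, then only $\varepsilon_i(x_v^0,x_v^1)$ can be non-zero, and $v$ maps with some degree $d$ onto the closure of an axis $D$. Near $s\in D\cap\Sigma$, the function $f^*a_i/\gamma_{v,i}$ on $v$ is a unit times $f^*a_i$ if $D\subset Q_i$, and a unit times $f^*b_i^{-1}$ if $D\subset P_i$. Thus $n_{v,i}(s)=\pm d$ for $s\in D$, with a sign independent of $s$, and $n_{v,i}(s)=0$ for $s\notin D$.
\end{itemize}
In each case the summand of \eqref{difference} lies in $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{invariant}]
Let $T$ be a smooth connected projective curve over $\Kbar$, and let $Z\subset\Xbar_{\Kbar}\times T$ be an irreducible surface dominating $T$. We must show that $I(Z_t)$ modulo $\Lambda$ is independent of $t\in T(\Kbar)$. We are free to pull back to a finite cover of $T$ and to treat components separately. By semistable reduction for families of curves \cite[Theorem 2.4]{deJong}, \cite{Temkin}, and resolution of two-dimensional schemes, we may therefore assume the following. The curve $T$ has a regular projective model $\cT$ over a finite extension of $R$. There is a proper semistable curve $\cC\to\cT$ with smooth generic fibre, and a morphism $\cC\to\Xbar$ which induces a birational morphism $\cC_{\Kbar}\to Z$.

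The cycle $Z_t$ is the push-forward of $\cC_t$ \cite[Proposition 10.1]{Fulton}. So $I(Z_t)$ is the invariant of the pull-back of $\cC$ along the integral point of $\cT$ extending $t$. Each generic point $\eta$ of the special fibre of $\cT$ also gives an invariant $I_\eta$, by pulling back to $\cO_{\cT,\eta}$.

Let $\tau$ be a closed point of $\cT$ and put $S=\widehat\cO_{\cT,\tau}$. Proposition \ref{family} applies to the points $t$ reducing to $\tau$, and to the localisations of $S$ at the height one primes containing $p$. Hence all the $I(Z_t)$ and $I_\eta$ with $t$ or $\eta$ specialising to $\tau$ agree modulo $\Lambda$. The special fibre of $\cT$ is connected, and the theorem follows.
\end{proof}

\section{The Arithmetic and Geometry of Hilbert Modular Threefolds}\label{geometry}
\subsection{Integral Models}
Let $\cM$ be the stack over $\Z[1/2d_F]$ of abelian threefolds $A$ with real multiplication by $\cO$ and a $\mathfrak d^{-1}$-polarisation $\lambda$, in the sense of \cite{Rapoport}. Its complex points form the orbifold $\mathrm{SL}_2(\cO)\backslash\mathbb{H}^3$. The group $\cO_+^\times$ acts by scaling $\lambda$, and squares of units act trivially on isomorphism classes.

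Adding a symplectic level $4$ structure gives a smooth quasi-projective scheme $\cX^\circ$ over $\Z[\zeta_4,1/2d_F]$ with geometrically connected fibres. Let $\cX\to\cX^\circ$ classify in addition an $\cO$-stable isotropic finite flat subgroup $H\subset A[p]$ of order $p^3$. We write $X$ for the fibre of $\cX$ over $\Qbar$. The variety $M_0(p)$ is the quotient of $X$ by a finite group $G$, obtained by forgetting the level $4$ structure and the scaling of $\lambda$.

Away from $2pd_F$, the scheme $\cX$ has a smooth compactification whose boundary is a relative normal crossings divisor \cite{Rapoport,Lan}. At such primes the $2$-adic cohomology of $X$ is therefore unramified, and equal to that of the special fibre.

\subsection{The Special Fibre at $p$}
We now work over $R$, and number the three embeddings $\cO\to R$. The isogeny $A\to A/H$, and the isogeny $A/H\to A$ with which it composes to $p$, induce maps of line bundles
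\[
\Lie(A)_i\longrightarrow\Lie(A/H)_i\longrightarrow\Lie(A)_i .
\]
Let $P_i$ and $Q_i$ be the zero loci of the first and the second map.

\begin{theorem}[Pappas \cite{Pappas}, Stamm \cite{Stamm}; see also {\cite[\S2]{GK}}]
The scheme $\cX_R$ is flat over $R$, and with these divisors it satisfies \eqref{localmodel}.
\end{theorem}

Thus Theorem \ref{invariant} applies. To describe the axes, let $\omega_i$ be the dual of $\Lie(A)_i$ on $\cX^\circ_k$, and let $i^-$ be the index preceding $i$ under the action of Frobenius on embeddings. Verschiebung defines the partial Hasse invariant, a section of $\omega_{i^-}^{p}\otimes\omega_i^{-1}$. Let $Z_i$ be its divisor. Parts (1) and (2) below are due to Goren and Oort \cite{GO}, and part (3) is a case of \cite[Theorem 4]{vH}.

\begin{theorem}\label{strata}
\begin{enumerate}
\item The $Z_i$ are smooth and proper, and they meet transversally. Their triple intersection is the non-empty set of superspecial points.
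\item No $Z_i$ lies in the supersingular locus. If $p$ is totally split or inert in $F$, neither does any curve $Z_i\cap Z_j$. Otherwise, number the embeddings so that $1$ belongs to the prime of degree one; then $Z_2\cap Z_3$ does not lie in the supersingular locus.
\item Any intersection of the $Z_i$ which does not lie in the supersingular locus is irreducible.
\end{enumerate}
\end{theorem}

Verschiebung maps $H^1_{\mathrm{dR}}(A)_i$ onto $\omega_{i^-}^p$. Along $Z_i$ its kernel is $\omega_i$, and the polarisation identifies $H^1_{\mathrm{dR}}(A)_i/\omega_i$ with $\omega_i^{-1}$. So
\begin{equation}\label{relation}
\omega_i^{-1}\cong\omega_{i^-}^{p}\quad\text{on }Z_i .
\end{equation}

On $P_1\cap P_2\cap P_3$ the subgroup $H$ is the kernel of Frobenius. This locus maps isomorphically to $\cX_k^\circ$, and $Q_i$ cuts out $Z_i$ on it. On $Q_1\cap Q_2\cap Q_3$ we have $A=(A/H)^{(p)}$. This locus maps homeomorphically to $\cX_k^\circ$, and the $P_i$ correspond to the $Z_i$ in some order. We may therefore identify $\Sigma$ with the set of superspecial points of $\cX^\circ_k$. The subsets of $\Sigma$ cut out by axes are then those cut out by the irreducible components of the curves $Z_i\cap Z_j$.

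\subsection{Functions of Small Support}
The next result is our criterion for the non-vanishing of $I$.

\begin{proposition}\label{support}
A non-zero element of $\Lambda$ is non-zero at no fewer than $(p-1)^2/2$ points of $\Sigma$.
\end{proposition}
\begin{proof}
If $p$ is totally split or inert, the curves $Z_i\cap Z_j$ are irreducible. So $\Lambda$ consists of the constant functions, and it suffices to bound $\#\Sigma$ from below. In the split case, intersecting on the surface $Z_1$ gives $\#\Sigma=(p-1)^2(\omega_2\cdot\omega_3)$. In the inert case take $i^-=i-1$ modulo $3$, and let $w_i$ be the degree of $\omega_i$ on $Z_1\cap Z_2$. By \eqref{relation}, $w_1=-pw_3$ and $w_2=-pw_1$, so $\#\Sigma=pw_2-w_3=(p^3-1)w_3$. As $\Sigma$ is non-empty, $\#\Sigma\ge(p-1)^2$ in both cases.

In the remaining case, number the embeddings as in Theorem \ref{strata}(2). Form a bipartite graph with edge set $\Sigma$, whose vertices are the components of $Z_1\cap Z_2$ and of $Z_1\cap Z_3$ which meet $\Sigma$. These are curves on the smooth connected projective surface $Z_1$. Let $D\subset Z_1\cap Z_2$ be a vertex of valency $n_D$, and let $w_i=\deg\omega_i|_D$. By \eqref{relation}, $w_2=-pw_3$. Hence
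\[
n_D=pw_2-w_3=-(p^2+1)w_3,\qquad D^2=pw_3-w_2=2pw_3 .
\]
So $n_D\ge p^2+1$ and $D^2=-2pn_D/(p^2+1)$. The same holds for $D\subset Z_1\cap Z_3$.

Let $0\ne\phi\in\Lambda$. The irreducible curve $Z_2\cap Z_3$ contributes only constant functions to $\Lambda$. So there is a function $\psi$ on the vertices with $\phi(s)=\psi(D)-\psi(D')$, where $D\subset Z_2$ and $D'\subset Z_3$ are the ends of $s$. As $\psi$ is not constant, one of its level sets and the complement divide the vertices into two non-empty parts. Let $c$ be the number of edges between them. All these edges lie in the support of $\phi$.

Let $U$ and $U'$ be the sums of the curves in the two parts, and let $n$ be the sum of the valencies in the first. Then $U\cdot U'=c$, and
\[
U^2=(n-c)-\frac{2pn}{p^2+1}=\frac{(p-1)^2}{p^2+1}\,n-c\ \ge\ (p-1)^2-c .
\]
The same bound holds for $U'$. If $c<(p-1)^2/2$, both squares exceed $U\cdot U'\geq 0$, contrary to the Hodge index theorem.
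\end{proof}

\section{Hecke Operators and Modular Curves}\label{hecke}
For each admissible prime $\ell$ we fix a factorisation $\ell=\varpi_1\varpi_2\varpi_3$ into totally positive prime elements congruent to $1$ modulo $4$. Such $\varpi_1,\varpi_2$ exist by definition, and we may put $\varpi_3=\ell/\varpi_1\varpi_2$, since $\ell=N(\varpi_1)\equiv1\pmod 4$.

Let $T_{\ell,i}$ be the correspondence which sends $A$ to the sum of its quotients by the subgroups of order $\ell$ in $A[\varpi_i]$. Each quotient carries the induced level structure and the polarisation which pulls back to $\varpi_i\lambda$. These correspondences act on $\cX^\circ$, and on $\cX$ if $\ell\ne p$. They commute with each other and are finite \'etale away from $\ell$. Multiplication by $\varpi_i$ identifies $A/A[\varpi_i]$ with $A$, respecting all the structure, so each $T_{\ell,i}$ is its own transpose.

\subsection{An Operator which Kills Torsion}
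Fix an admissible prime $r$. Introduce variables $\alpha_i^\pm$ with $\alpha_i^+\alpha_i^-=r$ and $\alpha_i^++\alpha_i^-=T_{r,i}$. Taking the product over the eight choices of signs, put
\[
h(x)=\prod\bigl(x-(\alpha_1^\pm\alpha_2^\pm\alpha_3^\pm)^2\bigr),\qquad t=h(r^4).
\]
By symmetry, $t$ is a polynomial in the $T_{r,i}$ with integer coefficients. Modulo $2$ it becomes a product of eight non-zero Laurent polynomials in the $\alpha_i^+$. So \textit{the polynomial $t$ is non-zero modulo $2$}.

\begin{proposition}\label{torsion}
Suppose $p\ne r$. Let $z\in\B_1(X)$ be a torsion class which is fixed by $\sigma^2$ for every $\sigma\in\Gal(\Qbar/\Q(\zeta_4))$. Then $tz$ has odd order.
\end{proposition}
\begin{proof}
We first recall the congruence relation at $r$. The $r$-divisible group $A[\varpi_i^\infty]$ has dimension $1$ and height $2$. By Serre--Tate theory and the case of elliptic curves \cite{KM}, $T_{r,i}$ extends over $\Z_r$ to a correspondence whose projections are finite flat of degree $r+1$. In characteristic $r$, dividing by the kernel of Frobenius in $A[\varpi_i]$ defines an endomorphism $\Fr_i$ of $\cX_{\F_r}$. These endomorphisms commute, and their product is the Frobenius endomorphism $\Fr$, of degree $r^3$.

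The special fibre of $T_{r,i}$ contains the graph of $\Fr_i$ and its transpose. They are distinct, as one sees on the ordinary locus. So $\deg\Fr_i\le r$ for each $i$. Equality must then hold, and the special fibre is the sum of these two cycles. On cohomology with $2$-power torsion coefficients we obtain $T_{r,i}=\Fr_i^*+r(\Fr_i^*)^{-1}$, and hence $h((\Fr^*)^2)=0$. If $\sigma$ is an arithmetic Frobenius element at $r$, this reads
\begin{equation}\label{congruence}
h(r^4\sigma^{-2})=0\quad\text{on }H^3_{\text{\'et}}(X,\Q_2/\Z_2(2)).
\end{equation}

Now consider the maps
\[
H^3_{\text{\'et}}(X,\Q_2/\Z_2(2))\longleftarrow H^3_{\mathrm{mot}}(X,\Q_2/\Z_2(2))\longrightarrow\CH^2(X)[2^\infty]\longrightarrow\B_1(X)[2^\infty].
\]
The first is injective for every smooth variety, by the Merkurjev--Suslin theorem \cite{MS,SV}. The second is surjective by the coefficient sequence. The third is surjective because the algebraically trivial classes form a divisible group. All three commute with the Galois action and with finite correspondences. So \eqref{congruence} holds on $\B_1(X)[2^\infty]$. The $2$-primary component of $z$ is fixed by $\sigma^2$, and is therefore killed by $h(r^4)=t$.
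\end{proof}

\subsection{Special Curves}\label{special}
Let $\cY$ be the stack of elliptic curves, with universal curve $E$.

\begin{definition}
Let $n$ be a multiple of $2d_F$, and let $L\supset\Q(\zeta_4)$ be a number field unramified outside $n$. A \textit{special curve} over $\cO_L[1/n]$ consists of a scheme $C$ finite \'etale over $\cY_{\cO_L[1/n]}$, a morphism $f:C\to\cX^\circ$, and an $\cO$-linear isogeny $E\otimes\cO\to f^*A$ whose degree divides a power of $n$.
\end{definition}

The morphism $f$ is proper over $\cO_L[1/n]$ by the N\'eron--Ogg--Shafarevich criterion. As $C$ is affine, $f$ is finite. For a formal sum $Z=\sum n_a(C_a,f_a)$ of special curves, we define a function on the geometric points of $\cX^\circ_{\cO_L[1/n]}$ by
\[
\mu_Z(x)=\sum n_a\,\#f_a^{-1}(x).
\]
It is constructible. After inverting $\ell$, the correspondence $T_{\ell,i}$ takes special curves to special curves. Since it is its own transpose, $\mu_{T_{\ell,i}Z}=T_{\ell,i}\,\mu_Z$.

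Suppose $p\nmid n$, and let $C_0(p)\to C$ classify subgroups $H_E\subset E$ of order $p$. The image of $H_E\otimes\cO$ in $f^*A$ defines a finite morphism $C_0(p)\to\cX$. In this way $Z$ gives a $1$-cycle on $X$, which we again call $Z$. This is compatible with Hecke operators.

\begin{proposition}\label{half}
If $Z$ is a formal sum of special curves and $p\nmid n$, then $I(Z)$ is the class of $\frac12\mu_Z|_\Sigma$.
\end{proposition}
\begin{proof}
The points of $C_0(p)_R$ above $\Sigma$ are its supersingular points, and there is exactly one above each supersingular point of $C_k$. By \cite{DR}, the completed local ring at such a point is $R[[u,w]]/(uw-p)$, where $u$ is an equation for the vanishing of $\Lie(E)\to\Lie(E/H_E)$. The isogeny $A\to A/H$ agrees with $(E\to E/H_E)\otimes\cO$ up to isogenies of degree prime to $p$. So every $P_i$ pulls back to $\Div(u)$, and Theorem \ref{invariant} applies.
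\end{proof}

We need three particular sums of special curves. The threefold $E\otimes\cO$ has a canonical $\mathfrak d^{-1}$-polarisation $\lambda_E$, which gives a morphism $\cY\to\cM$. Compose it with a set of representatives of $\cO_+^\times/\cO^{\times2}$, pull back to $\cX^\circ$, and add the results. We call this sum $Y$.

For a point $x$ with underlying threefold $A$, consider isomorphism classes of pairs $(E,\phi)$, where $\phi:E\otimes\cO\to A$ is an $\cO$-linear isomorphism. We have $\phi^*\lambda=u\lambda_E$ for some $u\in\cO_+^\times$, and multiplying $\phi$ by a unit multiplies $u$ by its square. It follows that
\begin{equation}\label{muY}
\mu_Y(x)=\#\bigl(\{(E,\phi)\}/\cO^\times\bigr).
\end{equation}
In particular $\mu_Y(x)$ depends only on $A$ with its $\cO$-action.

For an admissible prime $q$, let $\cY_q\to\cY$ classify ordered triples $(L_1,L_2,L_3)$ of distinct subgroups of order $q$. We regard $L_i$ as a subgroup of $(E\otimes\cO)[\varpi_i]\cong E[q]$. The quotient of $E\otimes\cO$ by $L_1\oplus L_2\oplus L_3$, with the polarisation which pulls back to $q\lambda_E$, defines a morphism $\cY_q\to\cM$.

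Choose generators $e_1\in L_1$ and $e_2\in L_2$ with $e_1+e_2\in L_3$. Their Weil pairing is a primitive $q$-th root of unity, well defined up to the action of $\F_q^{\times2}$. Accordingly, after adjoining $\sqrt q$, the stack $\cY_q$ splits into two geometrically connected parts, which are exchanged by $\sqrt q\mapsto-\sqrt q$. Summing over units and pulling back as before, we obtain $Y_q^+$ and $Y_q^-$.

The cycles $Y_q^\pm$ on $X$ are $G$-invariant by construction. Their images in $M_0(p)$ are the curves $C_q^\pm$ of the introduction. As they are conjugate, they push forward to the same positive multiple of $C_q^+$ and $C_q^-$ respectively.

\begin{proposition}\label{markoff}
Let $q\ne p$ be admissible, write $T_i=T_{q,i}$, and put
\[
\Psi_q=T_1T_2T_3-T_1^2-T_2^2-T_3^2+2(q+1).
\]
Then $Y_q^++Y_q^-=\Psi_qY$ as cycles on $X$.
\end{proposition}
\begin{proof}
The cycle $T_1T_2T_3Y$ is obtained from all triples $(L_1,L_2,L_3)$, distinct or not. The distinct triples give $Y_q^++Y_q^-$. If all three subgroups are equal, the quotient is $(E/L_1)\otimes\cO$ with its canonical polarisation. These triples give $(q+1)Y$.

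Suppose $L_1=L_2\ne L_3$. This datum is equivalent to the curve $E'=E/L_1$ together with a cyclic subgroup of order $q^2$, namely the kernel of $E'\to E\to E/L_3$. Let $N_i$ be the lattice in $V_q(E)$ corresponding to $E/L_i$. Our threefold has $q$-adic lattice $(N_1,N_1,N_3)$. The quotient of $E'\otimes\cO$ by the corresponding cyclic subgroup of its $\varpi_3^2$-torsion has lattice $(N_1,N_1,q^{-1}N_3)$. Multiplication by $\varpi_3$ identifies the two, together with their polarisations and their subgroups $H$. So these triples give $(T_3^2-q-1)Y$. The other two cases are symmetric, and subtracting gives the formula.
\end{proof}

\section{Proof of Theorem \ref{THM1}}\label{proof1}
Fix an admissible prime $q_0\ne r$ and put $\Phi=t\,\Psi_{q_0}$. This is a polynomial in the six operators $T_{r,i}$ and $T_{q_0,i}$. It is non-zero modulo $2$, since both factors are, and it does not depend on $p$.

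\subsection{Non-Vanishing for One Prime}
We first check in characteristic $0$ that the curves in $\Phi Y$ do not cancel modulo $2$.

\begin{proposition}\label{odd}
There is a connected special curve $(C,f)$ over $\Z[\zeta_4,1/2rq_0d_F]$ such that $\mu_{\Phi Y}\circ f$ is odd at the generic point of $C$.
\end{proposition}
\begin{proof}
Let $E$ be a complex elliptic curve with transcendental $j$-invariant, and let $\ell\in\{r,q_0\}$. Homothety classes of lattices in $V_\ell(E)$ are the vertices of a tree, with base vertex $o$ given by the Tate module. The $\cO$-linear self-quasi-isogenies of $E\otimes\cO$ form the group $F^\times$. So a threefold which is $\cO$-linearly isogenous to $E\otimes\cO$ determines three vertices of this tree, one for each $\varpi_i$. The correspondence $T_{\ell,i}$ moves the $i$-th vertex to each of its neighbours. By \eqref{muY}, $\mu_Y$ vanishes unless the three vertices coincide, and $\mu_Y(E\otimes\cO)=1$.

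Among the monomials of $\Phi$ with odd coefficient, choose one, $M=\prod_{\ell,i}T_{\ell,i}^{\,d_{\ell,i}}$, of largest total degree. In each of the two trees, choose three non-backtracking paths from $o$, of lengths $d_{\ell,1},d_{\ell,2},d_{\ell,3}$, with no edge in common. Let $x$ be a point of $\cX^\circ$ reached from $E\otimes\cO$ by following these six paths.

For any monomial $M'$, the number $(M'\mu_Y)(x)$ is a sum over six-tuples of walks. The walks start at the ends of the six paths, and their lengths are the exponents of $M'$. A tuple contributes only if, in each tree, its three walks end at a common vertex. The sum of the distances from a vertex to the three starting points is at least $d_{\ell,1}+d_{\ell,2}+d_{\ell,3}$, with equality only at $o$. Hence, if $\deg M'\le\deg M$, there is no contribution unless $M'=M$ and each walk retraces its path. That tuple contributes $\mu_Y(E\otimes\cO)=1$.

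Thus $\mu_{\Phi Y}(x)$ is odd. The point $x$ is the image of a geometric generic point of one of the special curves in $MY$, and we take $C$ to be the connected component containing it.
\end{proof}

\begin{proposition}\label{nonzero}
There is a constant $p_0\ge 2rq_0d_F$, depending only on $F$, such that $\frac12\mu_{\Phi Y}|_\Sigma\notin\Lambda$ for every prime $p>p_0$.
\end{proposition}
\begin{proof}
Take $(C,f)$ as in Proposition \ref{odd}. The constructible function $\mu_{\Phi Y}\circ f$ is odd on a dense open subset of $C$. The complement meets all but finitely many fibres of $C$ in a bounded number of geometric points. On the other hand $C$ surjects onto $\cY$, so $C_k$ has at least $\lfloor p/12\rfloor$ supersingular points, and these map to $\Sigma$. Hence $\frac12\mu_{\Phi Y}|_\Sigma$ is non-zero in $(\Q/\Z)^\Sigma$ for large $p$.

The support of this function lies in the image of the supersingular points of the finitely many special curves in $\Phi Y$. Their degrees over $\cY$ do not depend on $p$, so the support has $O(p)$ elements. For large $p$ this is less than $(p-1)^2/2$, and Proposition \ref{support} applies.
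\end{proof}

\subsection{From One Prime to Infinitely Many}
From now on $p>p_0$ is fixed.

\begin{proposition}\label{chebotarev}
There is a set $\mathcal Q$ of admissible primes, of positive density and not containing $p$ or $r$, such that $\Psi_q\mu_Y\equiv\Psi_{q_0}\mu_Y\pmod2$ on $\Sigma$ for all $q\in\mathcal Q$.
\end{proposition}
\begin{proof}
Let $E_0$ be a supersingular elliptic curve over $k$. The ring $\mathcal R=\End(E_0)\otimes\cO$ is an order in a totally definite quaternion algebra $\mathbb{B}$ over $F$, and $\mathcal R$ is a matrix ring at all primes not above $p$. Consider the abelian threefolds with $\cO$-action which admit an $\cO$-linear isogeny of degree prime to $p$ from $E_0\otimes\cO$. Their isomorphism classes form the finite set
\[
\mathcal S=\mathbb{B}^\times\backslash\widehat{\mathbb{B}}^\times/\widehat{\mathcal R}^\times .
\]
Any two supersingular elliptic curves over $k$ are linked by an isogeny of degree prime to $p$. So by \eqref{muY}, $\mu_Y|_\Sigma$ comes from a function on $\mathcal S$, extended by zero. On such functions $T_{\ell,i}$ acts as the Hecke operator of the prime $(\varpi_i)$.

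Let $\mathbb T\subset\End(\Z^{\mathcal S})$ be the ring generated by the Hecke operators $T_{\mathfrak q}$ with $\mathfrak q\nmid2p$. It is commutative and reduced. Hence there is an integer $n$ such that any element of $\mathbb T$ whose eigenvalues in $\overline{\Z}_2$ are all divisible by $2^n$ lies in $2\mathbb T$.

By the Jacquet--Langlands correspondence, each system of eigenvalues comes either from a character or from a Hilbert cusp form of parallel weight $2$. In both cases there is a continuous representation $\Gal(\Qbar/F)\to\mathrm{GL}_2(\overline{\Z}_2)$, unramified outside $2p$, whose Frobenius traces are these eigenvalues; for cusp forms see \cite{Carayol}. Let $L$ be the Galois closure over $\Q$ of the field generated by the narrow ray class field of modulus $4$ and by the fields which these representations cut out modulo $2^n$. It is unramified outside $2pd_F$, and in particular at $q_0$. The class of $T_{\mathfrak q}$ in $\mathbb T/2\mathbb T$ depends only on the Frobenius class of $\mathfrak q$ in $\Gal(L/F)$.

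Let $\mathcal Q$ be the set of primes $q\nmid 2prd_F$ with the same Frobenius class as $q_0$ in $\Gal(L/\Q)$. It has positive density by Chebotarev's theorem. Each $q\in\mathcal Q$ is admissible, and the three primes above it have the same Frobenius classes in $\Gal(L/F)$ as those above $q_0$, in some order. The polynomial $\Psi_q$ is symmetric and its constant term is even. So $\Psi_q\equiv\Psi_{q_0}\pmod{2\mathbb T}$.
\end{proof}

\begin{corollary}\label{infinite}
For $q\in\mathcal Q$, the class $z_q=Y_q^+-Y_q^-$ has infinite order in $\B_1(X)$.
\end{corollary}
\begin{proof}
By Proposition \ref{half}, $2I(tY_q^-)=0$. Propositions \ref{markoff}, \ref{half} and \ref{chebotarev} then give, modulo $\Lambda$,
\[
I(tz_q)=I(tY_q^++tY_q^-)=I(t\Psi_qY)=\tfrac12\,t\Psi_q\mu_Y|_\Sigma=\tfrac12\,t\Psi_{q_0}\mu_Y|_\Sigma=\tfrac12\mu_{\Phi Y}|_\Sigma .
\]
By Proposition \ref{nonzero} this element has order exactly $2$. So $tz_q$ does not have finite odd order. But $z_q$ is defined over $\Q(\zeta_4,\sqrt q)$, and is therefore fixed by all squares in $\Gal(\Qbar/\Q(\zeta_4))$. By Proposition \ref{torsion}, it is not torsion.
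\end{proof}

\subsection{Linear Independence}
The group $\Gal(\Qbar/\Q(\zeta_4))$ acts on $z_q$ through the quadratic character attached to $\sqrt q$. These characters are distinct for distinct $q$. By Corollary \ref{infinite}, the $z_q$ with $q\in\mathcal Q$ are therefore linearly independent in $\B_1(X)\otimes\Q$.

The $z_q$ are $G$-invariant, so by Proposition \ref{birational}(2) their images in $\B_1(M_0(p))\otimes\Q$ remain independent. These images are non-zero multiples of the cycles $C_q^+-C_q^-$. By Proposition \ref{birational}(1), the Griffiths group of $M_0(p)$ has infinite rank. This proves Theorem \ref{THM1}.\qed

\begin{remark}
Each $z_q$ is homologically trivial on $X$, with rational coefficients. Indeed, an inertia group at $q$ acts trivially on $H^4_{\text{\'et}}(X,\Q_2(2))$, and it contains an element which exchanges $Y_q^+$ and $Y_q^-$.
\end{remark}

\section{Proof of Theorem \ref{THM2}}\label{proof2}
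Let $p>p_0$ be a prime factor of $N$, and let $\Gamma\subset\Gamma_0(N)$ have finite index. The map $\Gamma\backslash\mathbb H^3\to M_0(p)$ is a finite surjection of quasi-projective varieties. By Theorem \ref{THM1} and Proposition \ref{birational}, the Griffiths group of $\Gamma\backslash\mathbb H^3$ has infinite rank.

If $c$ is the number of primes up to $p_0$, then at most $(1+\log_2x)^c$ integers $N\le x$ have no prime factor greater than $p_0$. This gives (1). For (2), the group defining any Hilbert modular threefold for $F$ is commensurable with $\Gamma_0(p)$ modulo the centre, and the intersection of the two groups defines the required cover.\qed

\end{document}
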